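\documentclass[11pt,reqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\Comm}{\operatorname{Comm}}
\newcommand{\cD}{\mathcal D}

\title{\bf Percolation at the uniqueness threshold\\ beyond exponential growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
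\maketitle

\noindent\textbf{Abstract.}
Hutchcroft and Pan proved that percolation on a group with an amenable $wq$-normal subgroup of exponential growth does not have a unique infinite cluster at the uniqueness threshold $p_u$. They conjectured that a strong form of this property is governed by the first $\ell^2$-Betti number. We prove the following.
\begin{itemize}
\item No growth hypothesis is needed when the group is nonamenable and the infinite amenable subgroup is normal, or merely commensurated. For a general amenable $wq$-normal subgroup, it is enough that it contain a finitely generated group growing faster than $n^{C\log\log n}$ for every $C$.
\item Non-uniqueness at $p_u$ holds for every nonelementary hyperbolic group whose boundary cannot be disconnected by removing at most two points. These include the fundamental groups of closed hyperbolic manifolds of dimension at least three. They also include groups with positive first $\ell^2$-Betti number, so the conjecture is false.
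\end{itemize}
The proofs use cluster repulsion, a cluster resampling inequality, and the structure of sparse factors of i.i.d.

\section{Introduction}

Let $G$ be a Cayley graph of a finitely generated group. In \textbf{Bernoulli bond percolation} $G_p$, the edges of $G$ are independently declared \textbf{open} with probability $p$, and the components of the open subgraph are called \textbf{clusters}. The \textbf{critical parameter} $p_c$ is the infimum of the $p$ for which an infinite cluster exists almost surely. The \textbf{uniqueness threshold} $p_u$ is the infimum of the $p$ for which there is almost surely exactly one.

The two basic conjectures of Benjamini and Schramm \cite{BS96} about $p_c$ have recently been settled in preprints of OpenAI: there is no infinite cluster at $p_c$ when $p_c<1$ \cite{OA1}, and $p_c<p_u$ when $G$ is nonamenable \cite{OA2}. These results leave open what happens \emph{at} $p_u$ on a nonamenable graph, where the answer depends on the graph. The infinite cluster is unique at $p_u$ on graphs with infinitely many ends and on nonamenable planar graphs \cite{BS01}. It is not unique on Kazhdan groups \cite{LS} or on nonamenable products \cite{Sch,Per}. Gaboriau and Tucker-Drob \cite{GTD} extended the last result to nonamenable groups generated by two commuting infinite finitely generated subgroups, and to related examples such as Baumslag--Solitar groups. Hutchcroft and Pan \cite{HP} then proved non-uniqueness at $p_u$ for groups with an amenable $wq$-normal subgroup of exponential growth, such as lamplighters over nonamenable groups.

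In this paper we weaken, and for normal subgroups remove, the growth hypothesis of \cite{HP}. We also treat a large class of hyperbolic groups, which have no subgroups of this kind. We begin with a concrete consequence of our results.

\begin{theorem}\label{thm:concrete}
Let $\Gamma$ be a finitely generated nonamenable group. Every Cayley graph of $\Gamma$ has non-uniqueness at $p_u$ in each of the following cases.
\begin{enumerate}
\item $\Gamma$ has an infinite amenable normal subgroup.
\item $\Gamma$ is the fundamental group of a closed hyperbolic manifold of dimension at least three, or of a compact hyperbolic $3$-manifold with totally geodesic boundary.
\end{enumerate}
\end{theorem}

\subsection{Amenable subgroups}

We work in the relative framework of \cite{HP}. Let $G$ be a Cayley graph of a finitely generated group $\tilde\Gamma$ and let $\Gamma\le\tilde\Gamma$ be infinite. A cluster is \textbf{$\Gamma$-infinite} if it contains infinitely many elements of $\Gamma$. We say that $\Gamma$ \textbf{has uniqueness at $p$} if $G_p$ has exactly one $\Gamma$-infinite cluster a.s. We write $p_c(\Gamma;G)$ and $p_u(\Gamma;G)$ for the thresholds for existence and for uniqueness of such a cluster.

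\begin{defn}[\cite{HP}]
An infinite countable group $\Gamma$ is an \textbf{obstacle to uniqueness} if, for every such $\tilde\Gamma\ge\Gamma$ and $G$, it does not have uniqueness at $p_u(\Gamma;G)$.
\end{defn}

Taking $\tilde\Gamma=\Gamma$ shows that a finitely generated obstacle has non-uniqueness at $p_u$, and hence $p_u<1$, on all of its Cayley graphs.

An infinite subgroup $H\le\Gamma$ is \textbf{$wq$-normal} if for every proper subgroup $I<\Gamma$ containing $H$ there is $g\notin I$ with $I\cap gIg^{-1}$ infinite. The \textbf{commensurator} $\Comm_\Gamma(H)$ is the group of $g\in\Gamma$ for which $H\cap gHg^{-1}$ has finite index in both $H$ and $gHg^{-1}$. We call $H$ \textbf{commensurated} if $\Comm_\Gamma(H)=\Gamma$. Normal subgroups are commensurated, and infinite commensurated subgroups are $wq$-normal. The main theorem of \cite{HP} is as follows.

\begin{theorem}[{\cite[Theorem 1.13]{HP}}]\label{thm:HP}
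Let $H$ be an amenable $wq$-normal subgroup of a countable group $\Gamma$. If $\limsup_n|S^n\cap H|^{1/n}>1$ for some finite $S\subseteq\Gamma$, then $\Gamma$ is an obstacle to uniqueness.
\end{theorem}

Our first theorem moves the growth condition from $H$ to its commensurator, and weakens it to a condition only slightly stronger than superpolynomial growth.

\begin{theorem}[Amenable subgroups of arbitrary growth]\label{thm:main}
Let $H$ be an infinite amenable $wq$-normal subgroup of a countable group $\Gamma$. Suppose that $\Comm_\Gamma(H)$ contains a finite set $S$ with
\begin{equation}\label{eq:growth}
\lim_{n\to\infty}\frac{\log|S^n|}{\log n\,\log\log n}=\infty .
\end{equation}
Then $\Gamma$ is an obstacle to uniqueness. In particular, every countable nonamenable group with an infinite amenable commensurated subgroup is an obstacle to uniqueness.
\end{theorem}

Theorem~\ref{thm:main} strengthens Theorem~\ref{thm:HP} whenever the set $S$ in that theorem commensurates $H$, for instance when $H$ is normal or $S\subseteq H$. One of its ingredients is a relative version of the absence of percolation at criticality, which does not require amenability.

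\begin{theorem}[No percolation at relative criticality]\label{thm:critical}
Let $G$ be a Cayley graph of a finitely generated group $\tilde\Gamma$, and let $H\le\tilde\Gamma$ contain a finite set $S$ satisfying \eqref{eq:growth}. Then there is almost surely no $H$-infinite cluster at $p_c(H;G)$.
\end{theorem}

The case $H=\tilde\Gamma$ is contained in \cite{OA1}, which followed the partial results of \cite{H16,HH}. It is the relative statement that has consequences at $p_u$. For example, Grigorchuk's group of intermediate growth satisfies \eqref{eq:growth} by \cite{Gri}. It is therefore an obstacle to uniqueness, and so is each of its HNN extensions over infinite subgroups.

The other ingredient also applies to inner amenable groups. We call $\Gamma$ \textbf{inner amenable} if it has finite subsets $F_n$ with $|F_n|\to\infty$ and $|g^{-1}F_ng\,\triangle\, F_n|=o(|F_n|)$ for every $g\in\Gamma$. Equivalently, $\Gamma$ carries an atomless conjugation-invariant mean. Results for ``most'' such groups were announced without proof in \cite{GTD}.

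\begin{theorem}[Inner amenable groups]\label{thm:inner}
Every finitely generated, nonamenable, inner amenable group is an obstacle to uniqueness.
\end{theorem}

\begin{remark}
We do not know whether the factor $\log\log n$ can be removed from Theorem~\ref{thm:critical}, or whether $\Z^2$ is an obstacle to uniqueness. We also do not improve Theorem~\ref{thm:HP} when its set $S$ fails to commensurate $H$, and we use that theorem in one case of the proof of Theorem~\ref{thm:main}.
\end{remark}

\subsection{Hyperbolic groups and the Betti number conjecture}

Our second main theorem gives obstacles to uniqueness of a different kind.

\begin{theorem}[Hyperbolic groups]\label{thm:hyp}
Let $\Gamma$ be a nonelementary hyperbolic group such that $\partial\Gamma\setminus P$ is connected for every set $P$ of at most two points. Then $\Gamma$ is an obstacle to uniqueness.
\end{theorem}

The hypothesis holds for every one-ended hyperbolic group that is not virtually a surface group and does not split over a two-ended subgroup \cite{Bow,Swa}. It holds for cocompact lattices of real hyperbolic space $\mathbb H^d$ when $d\ge3$, since the boundary is then $S^{d-1}$. The conclusion fails for surface groups by \cite{BS01}.

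Hutchcroft and Pan conjectured \cite[Conjecture 1.18]{HP} that an infinite finitely generated group is an obstacle to uniqueness exactly when it is not virtually cyclic and its first $\ell^2$-Betti number $\beta_1$ vanishes. One direction of this is false.

\begin{corollary}\label{cor:counter}
There is a finitely presented group with $\beta_1>0$ that is an obstacle to uniqueness.
\end{corollary}

\begin{proof}
Let $M$ be a compact hyperbolic $3$-manifold with nonempty totally geodesic boundary; see \cite{KM} for examples. The group $\Gamma=\pi_1(M)$ is hyperbolic and its boundary is a Sierpi\'nski carpet \cite{KK}, which stays connected when two points are removed. So Theorem~\ref{thm:hyp} applies. Since $M$ is aspherical and homotopy equivalent to a finite $2$-complex, the $\ell^2$ Euler--Poincar\'e formula \cite[Theorem 1.35]{Luck} gives $\beta_1(\Gamma)\ge-\chi(M)=-\chi(\partial M)/2>0$.
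\end{proof}

The other direction of the conjecture remains open. Theorem~\ref{thm:concrete} follows from Theorems~\ref{thm:main} and~\ref{thm:hyp}.

\medskip
\noindent\textbf{Organization.}
Section~\ref{sec:background} lists the results we quote and turns uniqueness at $p_u$ into an almost constant labelling by clusters at a smaller parameter. Section~\ref{sec:repulsion} uses cluster repulsion to prove Theorem~\ref{thm:inner} and the case of Theorem~\ref{thm:main} in which the commensurator is nonamenable. Section~\ref{sec:growth} proves Theorem~\ref{thm:critical} and completes the proof of Theorem~\ref{thm:main}. Section~\ref{sec:hyp}, which depends only on Section~\ref{sec:background}, proves Theorem~\ref{thm:hyp}.

\section{Background}\label{sec:background}

Throughout, $G$ is a Cayley graph of $\tilde\Gamma$, which acts on it by left multiplication, and $o$ is the identity. We couple all parameters by taking i.i.d.\ uniform variables $(U_e)$ in $[0,1]$ and opening $e$ in $G_p$ when $U_e\le p$. We write $K_x$ for the cluster of $x$ and $\tau_p(x,y)$ for the probability that $x$ and $y$ are connected in $G_p$. An edge \textbf{touches} a set if it has an endpoint in that set.

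\subsection{Subgroup relativization and cluster repulsion}

\begin{theorem}[{\cite[Theorems 1.4 and 1.7, Proposition 1.10]{HP}}]\label{thm:tools}
Let $H\le\Gamma\le\tilde\Gamma$ be infinite groups and let $p\in[0,1]$.
\begin{enumerate}
\item $\Gamma$ has uniqueness at $p$ if and only if $\inf_{x,y\in\Gamma}\tau_p(x,y)>0$.
\item If $H$ is amenable, then $G_p$ has at most one $H$-infinite cluster a.s.
\item If $H$ is $wq$-normal in $\Gamma$, then $H$ has uniqueness at $p$ if and only if $\Gamma$ does.
\end{enumerate}
\end{theorem}

The existence of an $H$-infinite cluster is a tail event. Items 2 and 3 therefore show that, for $H$ amenable and $wq$-normal in $\Gamma$,
\begin{equation}\label{eq:equiv}
\Gamma\text{ has uniqueness at }p\quad\Longleftrightarrow\quad\P_p(|K_o\cap H|=\infty)>0.
\end{equation}
We also use Tim\'ar's cluster repulsion theorem \cite{Tim}, in the form given in \cite[Corollary 4.3]{HP}.

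\begin{theorem}\label{thm:Timar}
Fix $p\in[0,1]$. Almost surely, for all distinct clusters $K,K'$ of $G_p$ and all $r$, only finitely many pairs $(u,v)\in K\times K'$ are at distance at most $r$ in $G$.
\end{theorem}

\subsection{Labellings by clusters}

Fix an infinite subgroup $\Gamma\le\tilde\Gamma$. A \textbf{$p$-labelling} assigns a cluster $\ell(x)$ of $G_p$ to each $x\in\Gamma$, as a measurable $\Gamma$-equivariant function of $(U_e)$. In particular $\P(\ell(x)\ne\ell(y))=\P(\ell(o)\ne\ell(x^{-1}y))$. The next two lemmas follow the pattern of \cite{LS,Per}.

\begin{lemma}\label{lem:label}
Suppose that $\Gamma$ has uniqueness at $p_*$. For every finite $T\subseteq\Gamma$ and $\eps>0$ there are $p\in(0,p_*)$, a finite set $N\subseteq\Gamma$ and a $p$-labelling $\ell$ such that $\ell(x)$ meets $xN$ for every $x\in\Gamma$, and
\[
\P(\ell(o)\ne\ell(t))\le\eps\qquad\text{for every }t\in T.
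\]
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the $\Gamma$-infinite cluster of $G_{p_*}$. Choose $N=\{g_1,\dots,g_m\}\subseteq\Gamma$ with $\P(\mathcal C\cap N=\emptyset)\le\eps/3$. Let $v(x)$ be the first of $xg_1,\dots,xg_m$ to lie in $\mathcal C$, or $xg_1$ if there is none. For each $t$, with probability at least $1-2\eps/3$ the vertices $v(o)$ and $v(t)$ are joined by a finite path on which $U_e<p_*$. If $p<p_*$ is close enough to $p_*$, they are therefore connected in $G_p$ with probability at least $1-\eps$ for every $t\in T$. Let $\ell(x)$ be the cluster of $v(x)$ in $G_p$.
\end{proof}

\begin{lemma}\label{lem:tau}
Let $\ell$ be a $p$-labelling with $p>0$. There is $c>0$ such that $\tau_p(o,x)\ge c$ for every $x\in\Gamma$ with $\P(\ell(o)\ne\ell(x))\le1/2$.
\end{lemma}

\begin{proof}
Choose a ball $Q$ of $G$ around $o$ that $\ell(o)$ meets with probability at least $7/8$. For $x$ as in the statement, $Q$ is connected to $xQ$ with probability at least $1/4$. By the Harris inequality, $\tau_p(o,x)\ge p^{2|E(Q)|}/4$.
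\end{proof}

\section{Commensurated subgroups and inner amenability}\label{sec:repulsion}

The idea of this section is to follow the pair of labels $(\ell(x),\ell(xh))$ as $x$ moves in a nonamenable group and $h$ stays in a finite set. Cluster repulsion forces every pair of \emph{distinct} labels to occupy a finite region. Nonamenability makes such regions rare when $\ell$ is almost constant.

\subsection{Pairs of labels}

Let $\Lambda\le\Gamma$ be nonamenable, with finite symmetric generating set $S$. Fix $\iota>0$ such that $\sum_{s\in S}|As\setminus A|\ge\iota|A|$ for all finite $A\subseteq\Lambda$. Applying this to level sets gives, for finitely supported $f:\Lambda\to[0,\infty)$,
\begin{equation}\label{eq:iso}
\sum_{s\in S}\sum_{x\in\Lambda}|f(xs^{-1})-f(x)|\ge2\iota\sum_{x\in\Lambda}f(x).
\end{equation}

\begin{lemma}\label{lem:pairs}
Let $H\le\Gamma$, let $(\phi_s)_{s\in S}$ be bijections of $H$, and let $T\subseteq\Gamma$ be a finite set containing $S$ and all the elements $h^{-1}s\phi_s(h)$ with $h\in H$, $s\in S$. Let $\ell$ satisfy the conclusion of Lemma~\ref{lem:label} for $T$ and $\eps$. Then every finite $F\subseteq H$ satisfies
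\[
\iota\sum_{h\in F}\P(\ell(o)\ne\ell(h))\le2\eps|S||F|+\sum_{s\in S}|\phi_s(F)\setminus F|.
\]
\end{lemma}

\begin{proof}
Let $Y=\{(x,h)\in\Lambda\times F:\ell(x)\ne\ell(xh)\}$, and divide $Y$ into classes according to the value of $(\ell(x),\ell(xh))$. An element $(x,h)$ of the class with value $(K,K')$ gives vertices $u\in K\cap xN$ and $v\in K'\cap xhN$. Their distance is bounded in terms of $N$ and $F$, and each $u$ arises from finitely many $(x,h)$. By Theorem~\ref{thm:Timar}, every class is finite a.s.

The maps $\Phi_s(x,h)=(xs,\phi_s(h))$ are bijections of $\Lambda\times H$. For $a\in Y$ let $b(a)$ be the number of $s\in S$ for which $\Phi_s(a)$ is not in the class of $a$, and put $b=0$ off $Y$. Given a class $A$, let $f(x)=|\{h:(x,h)\in A\}|$. The corresponding function for $\Phi_s(A)$ is $f(xs^{-1})$, so \eqref{eq:iso} yields
\[
\sum_{a\in A}b(a)=\frac12\sum_{s\in S}|\Phi_s(A)\,\triangle\,A|\ge\iota|A|.
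\]
For each class $A$ and each two elements $(x,h),(x',h')\in A$, send mass $b(x,h)/|A|$ from $x$ to $x'$. The mass-transport principle on $\Lambda$ gives
\[
\iota\sum_{h\in F}\P((o,h)\in Y)\le\sum_{h\in F}\E\, b(o,h).
\]
If $s$ is counted by $b(o,h)$, then $\phi_s(h)\notin F$, or $\ell(o)\ne\ell(s)$, or $\ell(h)\ne\ell(s\phi_s(h))$. Each of the last two events has probability at most $\eps$, and the claim follows.
\end{proof}

\subsection{Nonamenable commensurators}

\begin{prop}\label{prop:comm}
Let $H$ be an infinite amenable $wq$-normal subgroup of a countable group $\Gamma$. If $\Comm_\Gamma(H)$ is nonamenable, then $\Gamma$ is an obstacle to uniqueness.
\end{prop}

\begin{proof}
Write $H_g=H\cap gHg^{-1}$. The map $g\mapsto[H:H_g]/[gHg^{-1}:H_g]$ is a homomorphism from $\Comm_\Gamma(H)$ to the abelian group $\mathbb Q_{>0}$. Its kernel is therefore nonamenable, and contains a nonamenable group $\Lambda$ with a finite symmetric generating set $S$. Let $\iota$ be as above.

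For $s\in S$, the subgroups $H_s$ and $s^{-1}H_ss$ have the same finite index in $H$. Choose representatives $(a_i)$ and $(b_i)$ for their respective right cosets, and define a bijection of $H$ by
\[
\phi_s(ua_i)=s^{-1}us\,b_i\qquad(u\in H_s).
\]
If $h=ua_i$ then $h^{-1}s\phi_s(h)=a_i^{-1}sb_i$. So there is a finite set $T\subseteq\Gamma$ as in Lemma~\ref{lem:pairs}, and we may assume that $o\in T$. Note that $\phi_s(h)\in ThT$. Write $\partial(F)=\sum_s|\phi_s(F)\setminus F|$.

Suppose first that $\partial(F)>\iota|F|/8$ for all finite $F\subseteq H$ of size at least some $M\ge1$. Take $F_0\subseteq H$ of size $M$ and set $F_{n+1}=F_n\cup\bigcup_s\phi_s(F_n)$. Then $|F_n|\ge(1+\iota/(8|S|))^n$ and $F_n\subseteq(T\cup F_0)^{2n+1}\cap H$, so Theorem~\ref{thm:HP} applies.

Otherwise there are arbitrarily large finite $F\subseteq H$ with $\partial(F)\le\iota|F|/8$. Suppose that $\Gamma$ has uniqueness at $p_u(\Gamma;G)$ for some $G$. Take $p<p_u(\Gamma;G)$ and $\ell$ from Lemma~\ref{lem:label}, with $\eps=\iota/(16|S|)$. By Lemma~\ref{lem:pairs}, the average of $\P(\ell(o)\ne\ell(h))$ over each such $F$ is at most $1/4$. So this probability is at most $1/2$ for infinitely many $h\in H$, and Lemma~\ref{lem:tau} gives $\tau_p(o,h)\ge c>0$ for these $h$. By Fatou's lemma, $\P_p(|K_o\cap H|=\infty)\ge c$. Now \eqref{eq:equiv} shows that $\Gamma$ has uniqueness at $p$, a contradiction.
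\end{proof}

\subsection{Proof of Theorem~\ref{thm:inner}}

\begin{proof}
Suppose that $\Gamma$ has uniqueness at $p_u(\Gamma;G)$. We apply Lemma~\ref{lem:pairs} with $\Lambda=H=\Gamma$, $\phi_s(h)=s^{-1}hs$, $T=S$ and $\eps=\iota/(16|S|)$. This gives a $p$-labelling with $p<p_u(\Gamma;G)$ such that the average of $\P(\ell(o)\ne\ell(h))$ over $h\in F_n$ is at most $1/8+o(1)$.

Fix $g\in\Gamma$. Since $\P(\ell(g)\ne\ell(hg))=\P(\ell(o)\ne\ell(g^{-1}hg))$ and $F_n$ is almost invariant under conjugation, the same bound holds for the average of this probability. Hence the event
\[
E_h=\{\ell(h)=\ell(o)\text{ and }\ell(hg)=\ell(g)\}
\]
has probability at least $1/2$ for infinitely many $h$. So with probability at least $1/2$, infinitely many $E_h$ occur. On $E_h$ the cluster $\ell(o)$ meets $hN$ and the cluster $\ell(g)$ meets $hgN$, and the diameter of $hN\cup hgN$ does not depend on $h$. Theorem~\ref{thm:Timar} thus gives $\P(\ell(o)=\ell(g))\ge1/2$. As $g$ was arbitrary, Lemma~\ref{lem:tau} and Theorem~\ref{thm:tools} show that $\Gamma$ has uniqueness at $p$, a contradiction.
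\end{proof}

\section{Subgroups of intermediate growth}\label{sec:growth}

In this section we prove Theorem~\ref{thm:critical}. Fix $H\le\tilde\Gamma$, $p\in(0,1)$ and $n\ge1$. Call a set of vertices \textbf{large} if it contains at least $n$ elements of $H$, and put
\[
q(x,y)=\P_p(K_x\text{ and }K_y\text{ are large and distinct}).
\]
We bound $q$ for neighbours and then double the distance repeatedly. The treatment of superpolynomial growth in \cite{OA1} also bisects a path between two large clusters. It uses a depth-first search and an entropy estimate, and does not lose a factor of $\log\log n$. We use a short resampling argument instead. It needs no control on the number of vertices in a cluster, which matters here because clusters that are not large may still be infinite.

\subsection{A relative two-ghost inequality}

The following adapts Hutchcroft's two-ghost inequality \cite{H20}, which is based on the method of Aizenman, Kesten and Newman \cite{AKN}.

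\begin{lemma}\label{lem:ghost}
If $G_p$ has no $H$-infinite cluster a.s., then $q(x,y)\le12/(p\sqrt n)$ for all neighbours $x,y$ in $G$.
\end{lemma}

\begin{proof}
Let $e$ be an edge joining $x$ and $y$, let $\sigma\in\{1,2\}$ be the order of its stabilizer in $H$, and let $\omega$ be the configuration. Mark each element of $H$ independently with probability $1/n$, and call a cluster marked if it contains a mark. For a cluster $K$, let $m_0(K)$ and $m_1(K)$ be the numbers of closed and open edges of the orbit $He$ that touch $K$, and let $m=m_0+m_1$.

Let $\psi(K)\ge0$ be an $H$-invariant function of a cluster, the configuration and the marks, which vanishes when $K\cap H=\emptyset$. Let $j\in\{0,1\}$. For $g,h\in H$, send mass $\psi(K_h)/|K_h\cap H|$ from $g$ to $h$ if $ge$ touches $K_h$ and $\omega(ge)=j$. The mass-transport principle on $H$ gives
\begin{equation}\label{eq:mtp}
\E\Big[\one(\omega(e)=j)\sum_{K\text{ touched by }e}\psi(K)\Big]=\sigma\,\E\Big[\psi(K_o)\frac{m_j(K_o)}{|K_o\cap H|}\Big].
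\end{equation}
Taking $\psi=\one(K\cap H\ne\emptyset)$ shows that $\E[m(K_o)/|K_o\cap H|]\le2$. In particular $m(K)<\infty$ a.s.\ for every cluster meeting $H$, and for these we define $Z(K)=p\,m_0(K)-(1-p)m_1(K)$.

Let $J$ be the number of marked clusters touched by $e$, and let $\mathcal T$ be the event that $K_x$ and $K_y$ are marked and distinct. Opening $e$ decreases $J$ by one if $\mathcal T$ holds with $e$ closed, and otherwise leaves $J$ unchanged. Together with \eqref{eq:mtp}, this gives
\begin{equation}\label{eq:akn}
p\,\P(\mathcal T)=\E[(p-\omega(e))J]=\sigma\,\E\Big[\one(K_o\text{ is marked})\frac{Z(K_o)}{|K_o\cap H|}\Big].
\end{equation}

Explore the cluster of any vertex $v$ by breadth-first search, drawing the states of the edges of $He$ successively from an i.i.d.\ sequence. This shows that $Z(K_v)=Z_{m(K_v)}$ whenever it is defined, where $(Z_j)$ is a random walk with centred steps of variance at most $1/4$. Doob's $L^2$ inequality, applied to the martingale $Z_j$ and the reverse martingale $Z_j/j$, gives
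\[
\E\max_{j\le n}|Z_j|\le\sqrt n,\qquad\E\sup_{j\ge n}|Z_j|/j\le1/\sqrt n .
\]
Given $\omega$, the cluster $K_o$ is marked with probability at most $|K_o\cap H|/n$. So the event $m(K_o)\le n$ contributes at most $2/\sqrt n$ to the right side of \eqref{eq:akn}. For the event $m(K_o)>n$, apply \eqref{eq:mtp} with $\psi=\one(K\cap H\neq\emptyset,\ m>n)|Z|/m$ and sum over $j$. The contribution is at most $2\,\E\sup_{j\ge n}|Z_j|/j\le2/\sqrt n$. Thus $\P(\mathcal T)\le4/(p\sqrt n)$. Finally, a large cluster is marked with probability at least $1-\exp(-1)$, so $\P(\mathcal T)\ge q(x,y)/3$.
\end{proof}

\subsection{Resampling a cluster}

The next lemma iterates the resampling step in a three-point inequality of Gladkov and Zimin \cite{GZ}. The iteration is reminiscent of cluster popping \cite{GP}. We use the standard fact that, given the vertex set of a cluster, the edges not touching it are still distributed as Bernoulli percolation.

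\begin{lemma}\label{lem:three}
Let $x,y,z$ be vertices of $G$ and suppose that $\P_p(K_y\text{ is large})\ge\alpha$. Then for every integer $k\ge1$,
\[
q(x,z)\le e^{-\alpha k}+k\,\big(q(x,y)+q(y,z)\big).
\]
\end{lemma}

\begin{proof}
Let $\omega_0,\eta_1,\eta_2,\dots$ be independent copies of $G_p$. The clusters $K_x$ and $K_z$ will always be those of $\omega_0$. Given $\omega_t$, let $W_t$ be the cluster of $y$ in $\omega_t$. Let $\omega_{t+1}$ agree with $\eta_{t+1}$ on the edges touching $W_t$ and with $\omega_t$ elsewhere. By induction, $\omega_{t+1}$ has the law of $G_p$ and is independent of $(W_0,\dots,W_t)$. The sets $W_t$ are therefore i.i.d., and the first time $T\ge0$ at which $W_T$ is large satisfies $\P(T\ge k)\le e^{-\alpha k}$.

For $v\in\{x,z\}$, on the event $y\notin K_v$, we run the same procedure in the graph $G\setminus K_v$, using the restrictions of $\omega_0,\eta_1,\eta_2,\dots$. Call the resulting configurations $\omega^v_t$. Given $K_v$, each of them is Bernoulli percolation on $G\setminus K_v$. Hence the event
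\[
E^v_t=\{K_v\text{ is large},\ y\notin K_v,\text{ and the cluster of $y$ in $\omega_t^v$ is large}\}
\]
has probability exactly $q(v,y)$. It now suffices to show that if $K_x$ and $K_z$ are large and distinct and $T=t$, then $E_t^x\cup E_t^z$ occurs.

If $t=0$, then $W_0$ is large and differs from one of $K_x,K_z$, which proves the claim. Let $t\ge1$, so that $y\notin K_x\cup K_z$. We show by induction on $s\le t$ that $\omega_s$ agrees with $\omega_0$ on the edges inside $K_x$ and inside $K_z$, and restricts to $\omega_s^v$ on $G\setminus K_v$ for both $v$. If this holds for some $s<t$, then $K_x$ and $K_z$ are connected in $\omega_s$. Since $W_s$ is not large, it is disjoint from both. So no edge inside $K_x$ or $K_z$ is resampled. Moreover $W_s$ is also the cluster of $y$ in $\omega^v_s$, so the two procedures resample the same edges of $G\setminus K_v$. This completes the induction.

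If $W_t$ is disjoint from $K_x$, then $E^x_t$ occurs. Otherwise take an $\omega_t$-open path from $y$ to $K_x\cup K_z$, stopped when it first reaches this set. If it ends in $K_x$, then it avoids $K_z$, so the cluster of $y$ in $\omega^z_t$ contains $K_x$ and $E^z_t$ occurs. If it ends in $K_z$, then $E_t^x$ occurs by symmetry.
\end{proof}

\begin{corollary}\label{cor:path}
Suppose that $G_p$ has no $H$-infinite cluster a.s., and that $n\ge2$. Let $x$ and $z$ be joined by a path of length at most $2^j$, each vertex of which lies in a large cluster with probability at least $\alpha>0$. Then, with $k=\lceil\alpha^{-1}\log n\rceil$,
\[
q(x,z)\le(3k)^j\frac{12}{p\sqrt n}.
\]
\end{corollary}

\begin{proof}
The case $j=0$ is Lemma~\ref{lem:ghost}. For the inductive step, apply Lemma~\ref{lem:three} at a midpoint of the path, and use $e^{-\alpha k}\le1/n$ and $1+2k\le3k$.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:critical} and~\ref{thm:main}}

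\begin{proof}[Proof of Theorem~\ref{thm:critical}]
Write $p_*=p_c(H;G)$ and $\theta_n(p)=\P_p(|K_o\cap H|\ge n)$. Suppose that $\theta:=\P_{p_*}(|K_o\cap H|=\infty)>0$, so that in particular $p_*>0$. We claim that there are constants $C$ and $n_0$ such that, for all $p\in[p_*/2,p_*)$ and $n\ge n_0$,
\begin{equation}\label{eq:step}
\theta_n(p)\ge\theta/2\quad\Longrightarrow\quad\theta_n(p)-\theta_{2n}(p)\le Cn^{-1/8}.
\end{equation}

Let $L\ge1$ bound the distance in $G$ from $o$ to the elements of $S$. Any two elements of $S^r$ are joined by a path of length at most $2Lr$ that stays within distance $L$ of $H$. If $\theta_n(p)\ge\theta/2$, the Harris inequality shows that each vertex of this path lies in a large cluster with probability at least $\alpha=(p_*/2)^L\theta/2$. Set
\[
j=\Big\lfloor\frac{\log n}{8\log\log n}\Big\rfloor,\qquad r=\Big\lfloor\frac{2^j}{2L}\Big\rfloor .
\]
For large $n$ the integer $k$ of Corollary~\ref{cor:path} satisfies $3k\le(\log n)^2$, so that $(3k)^j\le n^{1/4}$. Hence $q(x,y)\le24p_*^{-1}n^{-1/4}$ for all $x,y\in S^r$. Also $\log r\,\log\log r$ is of order $\log n$, so \eqref{eq:growth} gives $|S^r|\ge n^2$ for large $n$.

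Let $Y$ be the proportion of $x\in S^r$ with $n\le|K_x\cap H|<2n$. Then $\E Y=\theta_n(p)-\theta_{2n}(p)$. Separating pairs of points according to whether they lie in the same cluster,
\[
(\E Y)^2\le\E Y^2\le\max_{x,y\in S^r}q(x,y)+\frac{2n}{|S^r|}\le24p_*^{-1}n^{-1/4}+\frac2n .
\]
This proves \eqref{eq:step}.

Increase $n_0$ so that $\sum_{i\ge0}C(2^in_0)^{-1/8}\le\theta/4$. The event $|K_o\cap H|\ge n_0$ is witnessed by finitely many open edges, so $\theta_{n_0}$ is left-continuous. Choose $p\in[p_*/2,p_*)$ with $\theta_{n_0}(p)\ge3\theta/4$. By \eqref{eq:step} and induction, $\theta_{2^in_0}(p)\ge\theta/2$ for every $i$. Thus $G_p$ has an $H$-infinite cluster, contradicting $p<p_*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $H'=\Comm_\Gamma(H)$. If $H'$ is nonamenable, apply Proposition~\ref{prop:comm}. Otherwise $H'$ is amenable, and it is $wq$-normal because it contains $H$. By \eqref{eq:equiv}, $p_u(\Gamma;G)=p_c(H';G)$, and uniqueness for $\Gamma$ at this parameter would give an $H'$-infinite cluster there. Theorem~\ref{thm:critical} rules this out. The last assertion of the theorem is a special case of Proposition~\ref{prop:comm}.
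\end{proof}

\section{Hyperbolic groups are obstacles to uniqueness}\label{sec:hyp}

We prove Theorem~\ref{thm:hyp} by repeatedly smoothing a labelling with a majority vote. The hypothesis on $\partial\Gamma$ means that the vote can fail only at points from which the old interface is seen in three different directions. Such points are rare when the interface is a finite set. A theorem of Fr\k{a}czyk transfers this estimate to sparse factors of i.i.d.

\subsection{Sparse factors of i.i.d.}

A random subset $B$ of a countable group $\Gamma$ is a \textbf{factor of i.i.d.} if it is an equivariant measurable function of i.i.d.\ random variables indexed by $\Gamma$. Its \textbf{density} is $\P(o\in B)$. Fr\k{a}czyk \cite{Fr} proved that the local statistics of such sets are approximated by those of finite sets as the density tends to zero; see also \cite{CMP} for trees. The next proposition is a form of his theorem. We include a proof, which is a variant of his construction of entropy support maps.

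\begin{prop}\label{prop:sparse}
Let $W\subseteq\Gamma$ be finite. Let $f$ be a function from subsets of $\Gamma$ to $[0,M]$ with $f(F)=f(F\cap W)$ and $f(\emptyset)=0$. Suppose that
\[
\sum_{x\in\Gamma}f(x^{-1}F)\le C|F|\qquad\text{for every finite }F\subseteq\Gamma .
\]
Then there is $\eps_0>0$ such that $\E f(B)\le(C+1)\eps$ for every factor of i.i.d.\ $B$ of density $\eps<\eps_0$.
\end{prop}

\begin{proof}
We may take the i.i.d.\ input to be uniform signs $(\sigma_i)$ indexed by $\Gamma\times\mathbb N$. By approximation, we may assume that $0<\eps<1$ and that $A_x=\{x\in B\}$ depends on finitely many signs. Order $\Gamma\times\mathbb N$ using further independent uniform variables. For an event $A$ of positive probability depending on finitely many signs, write $\P_A$ for the law conditioned on $A$, and define on $A$ the finitely supported vector
\[
\beta^A_i=\E_A\big[\sigma_i\mid\text{the order and the signs preceding }i\big].
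\]
Computing the $\P_A$-probability of the observed signs one at a time gives $\prod_i(1+\sigma_i\beta_i^A)=1/\P(A)$ on $A$. Under $\P_A$, the factor $1+\sigma_i\beta^A_i$ has conditional mean $1+(\beta_i^A)^2$ given the past. So $\E_A\prod_i\frac{1+\sigma_i\beta^A_i}{1+(\beta^A_i)^2}=1$, and hence
\begin{equation}\label{eq:long}
\E_A\exp(-\|\beta^A\|_2^2)\le\E_A\prod_i\big(1+(\beta_i^A)^2\big)^{-1}=\P(A).
\end{equation}
If $A'\subseteq A$ is another such event, the relative entropy of $\P_{A'}$ with respect to $\P_A$ is $\log(\P(A)/\P(A'))$. The chain rule and Pinsker's inequality give
\begin{equation}\label{eq:close}
\E_{A'}\|\beta^{A'}-\beta^A\|_2^2\le2\log\frac{\P(A)}{\P(A')}.
\end{equation}
Write $\beta^x=\beta^{A_x}$. If $A'=A_x\cap A_y$ has probability $u\eps>0$, two applications of \eqref{eq:close} yield
\begin{equation}\label{eq:close2}
\E\big[\one_{A'}\|\beta^x-\beta^y\|_2\big]\le2u\eps\sqrt{2\log(1/u)}\le2\eps.
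\end{equation}

For $x\in B$ the vector $\beta^x$ is nonzero, since $\eps<1$, and we define a probability measure on $\Gamma$ by
\[
m_x(v)=\|\beta^x\|_2^{-2}\sum_{k\in\mathbb N}(\beta^x_{(v,k)})^2 .
\]
For $x\notin B$ put $m_x=0$. This construction is equivariant, and $m_x$ is supported in $xW'$ for a fixed finite set $W'$. For $x,y\in B$, Cauchy--Schwarz gives $\|m_x-m_y\|_1\le4\|\beta^x-\beta^y\|_2/\|\beta^x\|_2$. Let $\lambda=\frac12\log(1/\eps)$. By \eqref{eq:long} and Markov's inequality, $\P(A_x,\ \|\beta^x\|_2^2<\lambda)\le\eps^{3/2}$. With \eqref{eq:close2}, we obtain
\begin{equation}\label{eq:tv}
\E\big[\one(x,y\in B)\|m_x-m_y\|_1\big]\le\eps\,\eta(\eps),\qquad\eta(\eps):=2\sqrt\eps+8/\sqrt\lambda .
\end{equation}

For $v\in\Gamma$ and $t\in(0,1)$, consider the finite set $F_{v,t}=\{x:m_x(v)>t\}\subseteq B$. Suppose that $B\cap W\neq\emptyset$. Then $F_{v,t}\cap W=B\cap W$ whenever $t<\min_{x\in B\cap W}m_x(v)$. The sum of these minima over $v$ is at least $1-\sum_{x,y\in B\cap W}\|m_x-m_y\|_1$. Since $f(B)=0$ when $B\cap W=\emptyset$, it follows from \eqref{eq:tv} that
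\[
\E f(B)\le\sum_{v\in\Gamma}\int_0^1\E f(F_{v,t})\,dt+M|W|^2\eps\,\eta(\eps).
\]
As $F_{v,t}$ has the law of $vF_{o,t}$, the first term is at most
\[
C\int_0^1\E|F_{o,t}|\,dt=C\sum_x\E\, m_x(o)=C\sum_x\E\, m_o(x^{-1})=C\eps .
\]
We conclude by noting that $\eta(\eps)\to0$ as $\eps\to0$.
\end{proof}

\subsection{Sets seen in three directions}

From now on $\Gamma$ is as in Theorem~\ref{thm:hyp}. Let $X$ be its Cayley graph for a finite symmetric generating set $S$, with metric $d$ and $|x|=d(o,x)$. All distances in the rest of the paper refer to $X$ rather than $G$. Write
\[
(a|b)_x=\tfrac12\big(d(x,a)+d(x,b)-d(a,b)\big),\qquad(a|b)=(a|b)_o .
\]
We extend this Gromov product to the compact space $\bar\Gamma=\Gamma\cup\partial\Gamma$ by taking the supremum of limits inferior, and fix an integer $\delta\geq1$ such that
\begin{equation}\label{eq:hyp}
(a|c)_x\ge\min\{(a|b)_x,(b|c)_x\}-\delta\qquad(a,b,c\in\bar\Gamma,\ x\in\Gamma).
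\end{equation}
We use the following standard facts \cite[Chapter III.H]{BH}. The product is $1$-Lipschitz in the base point and in any argument lying in $\Gamma$. It is bounded on the product of two disjoint compact subsets of $\bar\Gamma$. For $\eta\in\partial\Gamma$, the set $\{\eta':(\eta|\eta')\ge R\}$ is a neighbourhood of $\eta$, and $(v|\eta)=|v|$ if $v$ lies on a geodesic ray from $o$ to $\eta$.

Put $L=4\delta+3$. Given a constant $D$, a set $F\subseteq\Gamma$ and an integer $R$, let $\cD_R(F)$ be the set of $x\in\Gamma$ for which there are $a_1,a_2,a_3\in F$ with
\[
|d(x,a_i)-R|\le L\quad\text{for all }i,\qquad(a_i|a_j)_x\le D\quad\text{for all }i\ne j.
\]

\begin{lemma}\label{lem:detour}
There is a choice of $D$ such that for every large enough $R$ there are $g_1,\dots,g_5\in\Gamma$ of length $R$ with the following property. If $F\subseteq\Gamma$ and $x\notin\cD_R(F)$, then there is a connected set $U\subseteq X\setminus F$ which, for each $s\in S\cup\{o\}$, contains $xsg_i$ for at least three indices $i$.
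\end{lemma}

\begin{proof}
The boundary $\partial\Gamma$ is connected and has no cut point, so it is locally connected by a theorem of Bestvina and Mess \cite{BM}. Its connected open subsets are therefore path-connected. Fix distinct points $\eta_1,\dots,\eta_5\in\partial\Gamma$ and let $\Xi=\{s\eta_i:s\in S\cup\{o\},\,1\le i\le5\}$.

For each $(\xi,\zeta)\in\bar\Gamma^2$, our hypothesis gives a compact connected set $\mathcal C\subseteq\partial\Gamma\setminus\{\xi,\zeta\}$ containing $\Xi\setminus\{\xi,\zeta\}$. The points $\xi$ and $\zeta$ have compact neighbourhoods disjoint from $\mathcal C$. By compactness of $\bar\Gamma^2$, there is thus $D_0$ with the following property: for every $(\xi,\zeta)\in\bar\Gamma^2$ there is a connected set $\mathcal C\subseteq\partial\Gamma$, omitting at most two points of $\Xi$, such that
\begin{equation}\label{eq:avoid}
(\eta|\xi)\le D_0\quad\text{and}\quad(\eta|\zeta)\le D_0\qquad\text{for all }\eta\in\mathcal C.
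\end{equation}
Let $D=D_0+\delta$ and $R>D+L$. For $\eta\in\partial\Gamma$, let $\pi(\eta)$ be the vertex at distance $R$ on a fixed geodesic ray from $o$ to $\eta$, and put $g_i=\pi(\eta_i)$. If $(\eta|\eta')\ge R$, then \eqref{eq:hyp} gives $(\pi(\eta)|\pi(\eta'))\ge R-2\delta$. If $s\in S$, then $(s\pi(\eta)|s\eta)\ge R-1$, so $(s\pi(\eta)|\pi(s\eta))\ge R-1-\delta$. Hence
\begin{equation}\label{eq:proj}
d(\pi(\eta),\pi(\eta'))\le L\ \text{ if }(\eta|\eta')\ge R,\qquad d(s\pi(\eta),\pi(s\eta))\le L .
\end{equation}

By translation we may assume that $x=o$. Let $F'$ be the set of $v\in F$ with $||v|-R|\le L$. Since $o\notin\cD_R(F)$, a maximal subset of $F'$ with pairwise products at most $D$ has at most two elements. Also $(v|v)=|v|>D$ for $v\in F'$. So there are $\xi,\zeta\in\Gamma$ such that every $v\in F'$ has $(v|\xi)>D$ or $(v|\zeta)>D$. Take $\mathcal C$ as in \eqref{eq:avoid}, and let $U$ be the $L$-neighbourhood of $\pi(\mathcal C)$ in $X$.

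By \eqref{eq:proj}, the component of $U$ containing $\pi(\eta)$ is a locally constant function of $\eta\in\mathcal C$. So $U$ is connected. For each $s$, at least three of the five distinct points $s\eta_i$ lie in $\mathcal C$, and then $sg_i\in U$ by \eqref{eq:proj}. Finally, suppose that $v\in U\cap F$. Then $v\in F'$, and $(v|\eta)\ge R-L>D$ for some $\eta\in\mathcal C$. By \eqref{eq:hyp}, one of $(\eta|\xi)$ and $(\eta|\zeta)$ exceeds $D-\delta=D_0$, contradicting \eqref{eq:avoid}.
\end{proof}

Fix this value of $D$. The next lemma is the hyperbolic analogue of the fact that a finite tree has fewer branch points than leaves. It is a relative of the ``magic lemma'' of Benjamini and Schramm \cite{BSrec} and of its hyperbolic version \cite{H19}. The proof uses the farthest-point ordering of \cite{Gon}.

\begin{lemma}\label{lem:count}
There are constants $C_1$ and $R_1$ such that $\sum_{R\ge R_1}|\cD_R(F)|\le C_1|F|$ for every finite $F\subseteq\Gamma$.
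\end{lemma}

\begin{proof}
Let $D'=D+\delta$ and $R_1>L+3D'+\delta$. Implicit constants below depend only on $X$ and $D$. Suppose that $x\in\cD_R(F)$ with $R\ge R_1$. By \eqref{eq:hyp}, at most one of the three witnesses $a_i$ has $(a_i|o)_x>D'$. So two of them, $a$ and $b$, satisfy
\[
(a|o)_x,\ (b|o)_x,\ (a|b)_x\le D'.
\]
We have the identities
\[
|a|=|x|+d(x,a)-2(a|o)_x,\qquad t:=(a|b)=|x|+(a|b)_x-(a|o)_x-(b|o)_x,
\]
and similarly for $|b|$. They show that $t=|x|+O(1)$, that $|a|,|b|>t+\delta$, and that $a$ and $b$ belong to
\[
F_m=\{v\in F:||v|-m|\le L+2D'\},\qquad m=|x|+R.
\]
The pair $(x,m)$ determines $(x,R)$, and $\sum_m|F_m|=O(|F|)$. It therefore suffices to show that, for each $m$, the points $x$ arising in this way lie within distance $O(1)$ of a set of size at most $|F_m|$.

Order $F_m$ as $v_1,v_2,\dots$ as follows. Choose $v_1$ arbitrarily and set $t_1=0$. For $i\ge2$, let $v_i$ minimize $\max_{j<i}(v|v_j)$ among the remaining points $v$, and let $t_i$ be the minimum. Then $t_1\le t_2\le\cdots$ and $t_i\le|v_i|$. Let $w_i$ be the vertex at distance $\lfloor t_i\rfloor$ from $o$ on a geodesic to $v_i$.

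Given $x,a,b,t$ as above, let $k$ be the last index with $t_k\le t+\delta$. There is $i\le k$ with $(a|v_i)>t+\delta$. Indeed, if $a$ is among $v_1,\dots,v_k$ we take $v_i=a$, and otherwise $\max_{i\le k}(a|v_i)\ge t_{k+1}>t+\delta$. Similarly there is $j\le k$ with $(b|v_j)>t+\delta$. We have $i\ne j$, since otherwise \eqref{eq:hyp} would give $(a|b)>t$. By symmetry we may assume that $i>j$. Then
\[
t+\delta\ge t_i\ge(v_i|v_j)\ge t-2\delta,
\]
so $|w_i|=t+O(1)$. Each of $(w_i|v_i)=|w_i|$, $(v_i|a)$ and $(a|x)=|x|-(a|o)_x$ is at least $t-O(1)$. Hence $(w_i|x)\ge t-O(1)$, and $d(w_i,x)=|w_i|+|x|-2(w_i|x)=O(1)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:hyp}}

Let $G$ be a Cayley graph of a finitely generated group containing $\Gamma$. For a $p$-labelling $\ell$, define its \textbf{interface} and the density of the interface by
\[
B(\ell)=\{x\in\Gamma:\ell(x)\ne\ell(xs)\text{ for some }s\in S\},\qquad\eps(\ell)=\P(o\in B(\ell)).
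\]
The group $\Gamma$ acts freely on the oriented edges of $G$. We can realize $U_e$ as the sum modulo $1$ of independent uniform variables attached to the two orientations of $e$. Thus $B(\ell)$ is a factor of i.i.d.\ on $\Gamma$. Note also that $\ell$ is constant on connected subsets of $X\setminus B(\ell)$, and that
\begin{equation}\label{eq:lip}
\P(\ell(o)\ne\ell(g))\le|g|\,\eps(\ell)\qquad(g\in\Gamma).
\end{equation}

\begin{prop}\label{prop:smooth}
There are $\eps_0>0$ and $C_2<\infty$, depending only on $X$, such that for every $p$-labelling $\ell$ with $\eps(\ell)<\eps_0$ there is a $p$-labelling $\ell'$ with
\[
\eps(\ell')\le\eps(\ell)/2\qquad\text{and}\qquad\P(\ell'(o)\ne\ell(o))\le C_2\,\eps(\ell).
\]
\end{prop}

\begin{proof}
Let $I$ be a finite set of at least $2(C_1+1)$ integers, all large enough for Lemmas~\ref{lem:detour} and~\ref{lem:count}. The function $f(F)=|\{R\in I:o\in\cD_R(F)\}|$ is bounded, depends only on a fixed finite window, and vanishes at $\emptyset$. For finite $F$,
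\[
\sum_xf(x^{-1}F)=\sum_{R\in I}|\cD_R(F)|\le C_1|F|.
\]
Let $\eps_0$ be given by Proposition~\ref{prop:sparse}. Then $\E f(B(\ell))\le(C_1+1)\eps(\ell)$, so there is a deterministic $R\in I$ with
\[
\P\big(o\in\cD_R(B(\ell))\big)\le\eps(\ell)/2.
\]
Take $g_1,\dots,g_5$ from Lemma~\ref{lem:detour} for this $R$. Let $\ell'(x)$ be the cluster occurring at least three times among $\ell(xg_1),\dots,\ell(xg_5)$ if there is one, and let $\ell'(x)=\ell(x)$ otherwise. This is a $p$-labelling.

If $x\notin\cD_R(B(\ell))$, then $\ell$ is constant on the set $U$ of Lemma~\ref{lem:detour}, and this constant is the value of $\ell'(xs)$ for every $s\in S\cup\{o\}$. Hence $B(\ell')\subseteq\cD_R(B(\ell))$, which gives the first inequality. If $\ell'(o)\ne\ell(o)$, then $\ell(g_i)\ne\ell(o)$ for some $i$. So the second inequality follows from \eqref{eq:lip} with $C_2=5\max I$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hyp}]
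Suppose that $\Gamma$ has uniqueness at $p_u(\Gamma;G)$. By Lemma~\ref{lem:label} with $T=S$, there are $0<p<p_u(\Gamma;G)$ and a $p$-labelling $\ell_0$ with $\eps:=\eps(\ell_0)<\min\{\eps_0,1/(8C_2)\}$. Iterating Proposition~\ref{prop:smooth} gives $p$-labellings $\ell_n$ with
\[
\eps(\ell_n)\le2^{-n}\eps,\qquad\P(\ell_n(o)\ne\ell_0(o))\le2C_2\eps .
\]
By \eqref{eq:lip}, for every $g\in\Gamma$ and every $n$,
\[
\P(\ell_0(o)\ne\ell_0(g))\le4C_2\eps+2^{-n}|g|\eps .
\]
Letting $n\to\infty$ shows that this probability is at most $1/2$ for every $g$. By Lemma~\ref{lem:tau} and Theorem~\ref{thm:tools}, $\Gamma$ has uniqueness at $p$. This contradicts $p<p_u(\Gamma;G)$.
\end{proof}

\end{document}
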